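# Finite Hilbert stability of bicanonical curves and the Hassett–Keel program through α = 19/29

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over $\mathbb C$ and fix $(g,n)$ with $2g-2+n\ge3$. Put
$$d=4g-4+2n,\qquad N=3g-3+2n,\qquad\text{so that}\qquad 2d+\tfrac43n=\tfrac83N.$$
Let $V=\mathbb C^N$, $\mathbb P=\operatorname{Proj}\operatorname{Sym}V$ and $G=\mathrm{SL}(V)$. For a pointed curve write $\hat\omega=\omega(\sum p_i)$. The curve is *bi-log-canonical* if it is embedded in $\mathbb P$ by $|\hat\omega^2|$. Let $\overline M_{g,n}(\alpha)$ be the Proj of the section ring of $D_\alpha=K+\alpha\delta+(1-\alpha)\psi$ on $\overline{\mathcal M}_{g,n}$.

### Known results

- Hassett and Hyeon [HH] constructed $\overline M_g(7/10)$ and $\overline M_g(7/10-\varepsilon)$ from Chow and asymptotic Hilbert stability of bicanonical curves.
- Alper, Fedorchuk, Smyth and van der Wyck [AFSW] constructed the second flip, at $\alpha=2/3$, without GIT. For $\alpha>2/3-\varepsilon$, their stack $\overline{\mathcal M}_{g,n}(\alpha)$ of $\alpha$-stable curves has projective good moduli space $\overline M_{g,n}(\alpha)$, and $D_\alpha$ descends to an ample class on it.
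- Fedorchuk and Grimes [FG] presented this flip as a variation of GIT (VGIT) for $(g,n)=(2,1)$.
- Sixth Hilbert points of bicanonical curves were predicted to give $\overline M_g(2/3)$ [MS, AH, AFS1]. Finite Hilbert stability of the *general* bicanonical curve is proved in [AFS1].
- The unpointed program is complete for $g\le4$; see [ADLW] and its references. The next flip in general, at $19/29$, is posed in [AHL, Problem 5.7].
- Tasin and Viviani [TV] proved that smoothable $\Theta$-semistable curves are $\alpha$-stable for $\alpha>2/3-\varepsilon$. They expect the converse, and they also predict the next threshold. Gori, Modin and Pernice [GMP] constructed proper, non-projective moduli spaces of curves with $A_5$-singularities.

### New results

Set $\alpha(t)=\dfrac{28-6t}{40-3t}$.

| $t$ | $0$ | $1/3$ | $8/21$ | $2/5$ | $4/9$ | $1/2$ |
|---|---|---|---|---|---|---|
| $\alpha(t)$ | $7/10$ | $2/3$ | $45/68$ | $64/97$ | $19/29$ | $50/77$ |

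Let $\mathcal A$ be the stack of connected, reduced, locally planar curves of genus $g$ with $n$ distinct smooth marked points and $\hat\omega$ ample. An $A_5$-point is *dangling* if one branch is an unmarked smooth rational component meeting the rest of the curve only there.

**Theorem A.** There is a normal projective $G$-variety $X$, with ample linearizations $\mathcal L_t$ depending affinely on $t$, such that the following hold for rational $0<t<1/2$.

1. The stack $\mathcal U_t=[X^{ss}(\mathcal L_t)/\mathrm{PGL}(V)]$ is the complement in $\mathcal A$ of the stable base locus of $D_{\alpha(t)}$, and
$$X/\!\!/_{\mathcal L_t}G\cong\overline M_{g,n}(\alpha(t)).$$
2. For $t<1/3+\varepsilon$ we have $\mathcal U_t=\overline{\mathcal M}_{g,n}(\alpha(t))$. Thus the second flip is a VGIT wall-crossing for every $(g,n)$.
3. Curves in $\mathcal U_t$ have only singularities $A_1,\dots,A_4$ and dangling $A_5$. An $A_4$ requires $t\ge1/3$, and an $A_5$ requires $t\ge4/9$.
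4. The stack $\mathcal U_t$ can change only at $t=1/3,\ 8/21,\ 4/9$. It changes at $8/21$ if and only if $n=0$ and $g\ge5$ is odd. It changes at $4/9$ whenever $g\ge2$ and $(g,n)\ne(3,0),(3,1)$.

This gives projective modular log canonical models, in every genus, for $50/77<\alpha<7/10$. In particular it constructs the wall-crossing at $19/29$.

Let $\overline H_m$ be the closure of the locus of tuples ($m$-th Hilbert point, $p_1,\dots,p_n$) of smooth bi-log-canonical curves. Linearize it with weight $1$ on the Hilbert point and weight $\frac43\binom m2$ on each marked point.

**Theorem B.** For every $m\ge5$ there is an equivariant isomorphism $\overline H_m^{ss}\cong X^{ss}(\mathcal L_{2/m})$. Hence
$$\overline H_m/\!\!/G\cong\overline M_{g,n}\Big(\frac{14m-6}{20m-3}\Big).$$
The semistable points are exactly:

- the $(2/3+\varepsilon)$-stable curves, if $m\ge7$;
- the $2/3$-stable curves, if $m=6$;
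- the $(2/3-\varepsilon)$-stable curves, if $m=5$, except when $n=0$ and $g\ge5$ is odd.

If $(g,n)\ne(2,1)$, every smooth curve is stable for every $m\ge5$.

**Corollary C.** For $2/3-\varepsilon<\alpha<7/10$, the smoothable curves that are $\Theta$-semistable for $D_\alpha$ in the sense of [TV] are exactly the $\alpha$-stable curves.

We do not treat $m\le4$, and we do not list the forbidden subcurves in the new chambers.

The new idea is to replace the Hilbert point by two simpler tensors, the Chow form and a form recording the quadrics through a hyperplane section. Both can be controlled at arbitrary boundary points. We then follow Gieseker's indirect strategy [Gi] of showing that bad limits are unstable. We also use the Cornalba–Harris passage from invariants to sections [CH] and the characters of [AFS2].

## 2. The master space

### 2.1. Three tensors

For $Y\subset\mathbb P$, let $A_k=S^kV/I(Y)_k$ and $h_Y(k)=\dim A_k$. Call a Cohen–Macaulay (CM) curve $Y$ *good* if $H^1(\mathcal O_Y(1))=0$ and $h_Y(k)=kd+1-g$ for all $k\ge1$. Then $A_k=H^0(\mathcal O_Y(k))$ for $k\geq1$, and the ideal sheaf is 3-regular. Goodness is open in flat families. Smooth bi-log-canonical curves are good, because $d\ge2g+1$.

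Fix a basis $v_1,\dots,v_N$ of $V$. A good curve has the following nonzero tensors, each defined up to a scalar:

- its Hilbert point $H_m:\bigwedge^{h_Y(m)}S^mV\to\det A_m$;
- its Chow form $R(s,u)$, of bidegree $(d,d)$ in $s,u\in V$;
- the form $P(s;q_1,\dots,q_d)=H_2(sv_1,\dots,sv_N,q_1,\dots,q_d)$, where $q_j\in S^2V$.

If $s$ is a nonzerodivisor, $P(s;\cdot)$ is the Plücker vector of the quotient $S^2V\to A_2/sV$.

**Lemma 1.** Let $Y$ be a good limit of smooth bi-log-canonical curves. The value of $H_m$ on the elements
$$s^{m-1}v_i\quad(1\le i\le N),\qquad s^{m-k}u^{k-2}q_j\quad(2\le k\le m,\ 1\le j\le d)$$
is a nonzero constant times $R(s,u)^{\binom{m-1}2}P(s;q)^{m-1}$.

*Proof.* By continuity we may assume $Y$ smooth. For $s\ne0$, filter $A_m$ by the subspaces $s^{m-k}A_k$, $1\le k\le m$. The graded pieces are $V$ and $H^0(\mathcal O_{Y\cap\{s=0\}}(k))$ for $2\le k\le m$. The determinant is block triangular, so it equals $P(s;q)^{m-1}$ times a regular function of $(s,u)$. This function extends to a polynomial, and it is nonzero when $s,u$ have no common zero on $Y$. Up to a constant it is therefore a power of the irreducible polynomial $R$. Its degree in $u$ is $d\binom{m-1}2$. ∎

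Let $X_0$ be the closure of the locus of tuples $([R],[P],p_1,\dots,p_n)$ of smooth bi-log-canonical curves. Let $X$ be its normalization, and put
$$\mathcal L_t=\mathcal O(1-t,\ t,\ \tfrac43,\dots,\tfrac43).$$

### 2.2. The numerical criterion

Let $\rho(z)v_i=z^{a_i}v_i$ in some basis, with $a_i\ge0$, and put $|a|=\sum a_i$. For a tensor $T$, let $\nu(T)$ be the order of $T\circ\rho(z)$ at $z=0$. Since $P$ has total degree $N+2d$ in $V$, a point $x$ is semistable if and only if, for all $\rho$,
$$\mu_t(x,\rho):=(\tfrac83+t)|a|-(1-t)\nu(R)-t\nu(P)-\tfrac43\sum\nu(p_i)\ \ge\ 0.\tag{1}$$

For curves as in Lemma 1, that lemma gives
$$\nu(H_m)\le\tbinom{m-1}2\nu(R)+(m-1)\nu(P)+|a|.\tag{2}$$
The term $|a|$ comes from $v_1\wedge\dots\wedge v_N$. The Hilbert–Mumford index on $\overline H_m$ therefore satisfies
$$\mu^{(m)}:=\big(\tfrac83\tbinom m2+m\big)|a|-\nu(H_m)-\tfrac43\tbinom m2\sum\nu(p_i)\ \ge\ \tbinom m2\,\mu_{2/m}.\tag{3}$$

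We recall from [Mu, §2] that $\nu(R)$ is additive on cycles. Consider an integral curve on which some coordinate of weight zero is nonzero. For this curve, $\nu(R)$ is the total multiplicity of the ideal $(z^{a_i}v_i)_i$ on the product of the normalization with $\mathbb A^1$.

For a linear space $\Pi\subset\mathbb P$, let $W\subset V$ be its space of equations. Let $\rho_\Pi$ have weight $0$ on $W$ and weight $1$ on a complement $V'$. An integral curve in $\Pi$ contributes twice its degree to $\nu(R)$. Any other integral curve contributes the degree of the preimage of $\Pi$ in its normalization.

### 2.3. Boundary points

Every point of $X_0$ lifts to the closure of the smooth locus in $X_0\times\mathrm{Hilb}$. This gives a connected flat limit $\widetilde Y$. Let $Y$ be the CM curve obtained by removing its embedded points. Then $R$ is the Chow form of $Y$, the $p_i$ lie on $Y$, and by semicontinuity
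$$h_Y(k)\le h_{\widetilde Y}(k)\le kd+1-g\qquad(k\ge1).\tag{4}$$
Along a smoothing of $\widetilde Y$, the sections by a general hyperplane form a flat family. Taking limits of the quadrics through them gives:

> $(*)$ For general $s\in V$, the form $P(s;\cdot)$ is the Plücker vector of a $d$-dimensional quotient $B_s$ of $S^2V$. Restriction of quadrics to $Y\cap\{s=0\}$ factors through $B_s$.

**Lemma 2.** Let $Y'\subset Y$ be a CM subcurve with linear span $\Pi$, and let $c=\dim\Pi+1$. Let $h$ be the number of conditions that a general hyperplane section of $Y'$ imposes on quadrics. Put $b=0$ if $Y_{\rm red}\subset\Pi$, and $b=1$ otherwise. Then, for $\rho_\Pi$,
$$\nu(P)\ge c+2h+b.$$

*Proof.* Pass to the limit under $\rho_\Pi$. This replaces $P$ by its lowest-order part $P_0$, which is homogeneous of weight $\nu(P)$. It replaces $Y$ by a curve $Y_0\supset Y'$. We apply $(*)$ to this limit.

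If $b=1$, the connected curve $Y_0$ meets the disjoint spaces $\{W=0\}$ and $\{V'=0\}$. It then has a component contained in neither, so $WV'$ has nonzero image in $B_s$. Hence, for general $s$, the image of $WV$ in $B_s$ has a basis $q''$ drawn from $S^2W\cup WV'$, with at least $b$ elements in $WV'$. Put $j=d-\#q''$.

Write $s=w+\sigma$. Fix a general $w\in W$, and let $\sigma$ vary in a general two-dimensional subspace of $V'$. The map
$$\sigma\longmapsto P_0(w+\sigma;\,q'',\cdot)\in\textstyle\bigwedge^j(S^2V')^\vee$$
is homogeneous of some degree $e\le\nu(P)-b-2j$. Its general value is the Plücker vector of $S^2V'\to B_{w+\sigma}/WV$. It therefore defines a quotient bundle $\mathcal E$ of $S^2V'\otimes\mathcal O_{\mathbb P^1}$, of rank $j$ and degree at most $e$.

Restriction to $Y'\cap\{\sigma=0\}$ factors through the general fibre of $\mathcal E$. So $j\ge h$, and every quadric in the kernel of $S^2V'\to H^0(\mathcal E)$ vanishes on the CM curve $Y'$. Since $\mathcal E$ is globally generated,
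$$j+e\ge h^0(\mathcal E)\ge h_{Y'}(2)\ge c+h.$$
Thus $\nu(P)\ge b+j+(j+e)\ge b+2h+c$. ∎

Let $n_\Pi$ be the number of marked points in $\Pi$, and $d_\Pi$ the degree of the part of the cycle of $Y$ supported in $\Pi$. At a semistable point, Lemma 2 and (1) give
$$(1-t)\nu(R)+t(2h+b)+\tfrac43n_\Pi\le\tfrac83c,\qquad\text{where }\nu(R)\ge2d_\Pi+b.\tag{5}$$

### 2.4. Invariants as sections

Put $\kappa=\langle\hat\omega,\hat\omega\rangle=12\lambda-\delta+\psi$. Since $D_\alpha=(2-\alpha)\kappa-(11-12\alpha)\lambda$, the class
$$\Lambda_t=\tfrac43\kappa-(\tfrac83+t)\lambda$$
is a positive multiple of $D_{\alpha(t)}$. Let $\mathcal R_t$ be its section ring on $\overline{\mathcal M}_{g,n}$. Let $\mathcal I_t$ be the ring of invariant polynomials on $X_0$ of multidegrees $k(1-t,t,\frac43,\dots,\frac43)$. We use only sufficiently divisible degrees $k$.

The stack of all connected, reduced, locally planar curves with distinct smooth marked points is smooth. There are no local-to-global obstructions to deforming singularities. Outside codimension two, its curves are smooth or have a single node.

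*Separating nodes persist under specialization in this stack.* Indeed, suppose the two sides have genera $i$ and $g-i$. They specialize to connected subcurves $Y_1,Y_2$ of genera at least $i$ and $g-i$. The formula $g=p_a(Y_1)+p_a(Y_2)+Y_1\cdot Y_2-1$ forces equality of the genera and $Y_1\cdot Y_2=1$.

Hence the curves without an unmarked genus-zero tail attached at one node form an open substack $\mathcal G\supset\mathcal A$. Outside codimension two, $\mathcal G$ consists of nodal curves with $\hat\omega$ nef. Stabilization of such curves preserves $\kappa$ and $\lambda$. Therefore
$$\text{every element of }\mathcal R_t\text{ extends to a regular section on }\mathcal G.\tag{6}$$

Now let $\pi$ be a family of reduced Gorenstein curves with marked sections $\sigma_i$. Let $L$ be a line bundle of degree $d$ that is ample, globally generated and nonspecial on the fibres. The resultant $R$, the determinant $P$ and the evaluations at the $\sigma_i$ are tensors on $\pi_*L$. They take values in $\langle L,L\rangle$, in $\det\pi_*L^2-\det\pi_*L$, and in $\sigma_i^*L$ respectively. So $f\in\mathcal I_t$ of degree $k$ gives a section $f(L)$ of $k\Phi(L)$, where
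$$\Phi(L)=(1-t)\langle L,L\rangle+t(\det\pi_*L^2-\det\pi_*L)+\tfrac43\sum\sigma_i^*L-(\tfrac83+t)\det\pi_*L.$$
Using determinants of cohomology, $\Phi(L)$ makes sense for any $L$. The Riemann–Roch formula $\det R\pi_*L=\lambda+\frac12\langle L,L-\omega\rangle$ gives
$$\Phi(L)=\Lambda_t-\tfrac13\langle L-2\hat\omega,\ L-2\hat\omega\rangle.\tag{7}$$
If $\hat\omega$ is ample, then $\hat\omega^2$ is globally generated and nonspecial (see [TV, §2.2]). Taking $L=\hat\omega^2$ gives an inclusion $\mathcal I_t\subset\mathcal R_t$.

## 3. Semistable points are bi-log-canonical curves

Let $Q$ be the scheme of good bi-log-canonically embedded curves of $\mathcal A$. It is a locally closed subscheme of $\mathrm{Hilb}\times\mathbb P\times\dots\times\mathbb P$, and a $\mathrm{PGL}(V)$-torsor over an open substack of $\mathcal A$. In particular it is smooth. The map $Q\to X$ is injective and birational, hence an open immersion by Zariski's main theorem.

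**Proposition 3.** For $0<t<1/2$, we have $X^{ss}(\mathcal L_t)\subset Q$.

*Proof.* Let $x$ be semistable. Choose a map $(B,0)\to(X,x)$ from a smooth curve whose general point is a smooth bi-log-canonical curve. Let $\mathcal Y\to B$ be the resulting flat family, $\widetilde Y$ its special fibre, and $Y$ the CM curve of §2.3.

**Step 1: $Y$ is locally planar of multiplicity at most 3, and the marked points are smooth and distinct.**

Let $p\in Y$ have multiplicity $r$ and embedding dimension $e$, and let it carry $n_p$ markings. For $\rho=\rho_{\{p\}}$ we have $\nu(R)=r$.

Write $V=W\oplus\mathbb Cv_0$ and take $w\in W$ general. By $(*)$, $P(zv_0-w;\cdot)$ is a nonnegative power of $z$ times the Plücker vector of a free quotient $\mathcal B$ of $S^2V[[z]]$. Hence $\nu(P)$ is at least the colength in $\mathcal B$ of the submodule generated by $\rho(z)S^2V$.

Consider the map
$$S^2V[[z]]\to\widehat{\mathcal O}_{Y,p},\qquad q\mapsto q/v_0^2,\quad z\mapsto w/v_0.$$
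Its target has no $z$-torsion, so by $(*)$ it factors through $\mathcal B$. It is surjective modulo $\mathfrak m_p^2$, and it sends $\rho(z)S^2V$ into $\mathfrak m_p^2$. Thus $\nu(P)\ge1+e$, and (1) gives
$$(1-t)r+te+\tfrac43n_p\le\tfrac83.$$
At a singular point of a CM curve we have $2\le e\le r$. The claim follows.

**Step 2: a general hyperplane section of $Y$ imposes independent conditions on quadrics.**

Suppose not. Let $S$ be a minimal subscheme of the section that fails to do so, and put $r=h_S(1)\ge2$. Trivialize $\mathcal O(1)$ near $S$.

By minimality, the quadrics span a hyperplane $\ker\theta\subset\mathcal O_S$ containing no nonzero ideal. So the bilinear form $(y,y')\mapsto\theta(yy')$ is nondegenerate, and $V|_S$ is isotropic. Hence
$$\deg S\ge2r,\qquad h_S(2)\ge2r-1.$$
Moreover, any $\phi\in\mathcal O_S$ with $\phi\cdot V|_S\subset V|_S$ is a scalar. Indeed, $\theta(\phi\,\cdot)$ kills the quadrics, so it is a multiple of $\theta$.

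Near each point of $S$, the curve $Y$ is analytically a multiple of a smooth plane curve. Thus $S$ is the hyperplane section of a germ of CM subcurve $Y^\circ\subset Y$. For nearby $s\in V$, put $S_s=Y^\circ\cap\{s=0\}$. By generality, all the $S_s$ have the properties above. The linear forms vanishing on $S_s$ form a holomorphic subbundle $K_s\subset V$ of codimension $r$.

A local section $v$ of $K$ can be written as $v=\phi s$ on $Y^\circ$, with $\phi$ depending holomorphically on $s$. Differentiating in a direction $u\in V$ gives $\partial_uv=\phi u$ on $S_s$. Hence $\phi|_{S_s}$ is a scalar $\chi(v)$, and
$$\partial_uv\equiv\chi(v)\,u\pmod{K_s}.$$
Since $\chi(s)=1$, the subbundle $W_s=\ker\chi$ has codimension $r+1$ in $V$. If $w$ is a section of $W_s$, then $\partial_uw$ is a section of $K$. Equality of mixed partial derivatives gives
$$\chi(\partial_uw)\,u'\equiv\chi(\partial_{u'}w)\,u\pmod{K_s}.$$
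As $r\ge2$, this forces $\chi(\partial_uw)=0$ for all $u$. So $W_s$ is a constant subspace $W$, and it vanishes on $Y^\circ$.

Apply (5) to the largest CM subcurve of $Y\cap\{W=0\}$. Here $c\le r+1$, $d_\Pi\ge2r$ and $h\ge2r-1$. We obtain
$$\tfrac43r+b\le\tfrac83+2t<\tfrac{11}3,$$
so $r=2$ and $b=0$. Then $d_\Pi=d\ge6$, and (5) gives $12-6t\le8$, which is false.

**Step 3: $Y=\widetilde Y$, and this curve is good.**

Apply (5) to $Y'=Y$. Since $h=d$, it gives $c\ge N$. By Step 2, $h_Y(k)\ge h_Y(k-1)+d$ for $k\ge2$. So equality holds in (4), and $Y=\widetilde Y$. Step 2 also shows that $H^1(\mathcal O_Y(k-1))$ injects into $H^1(\mathcal O_Y(k))$ for $k\ge2$. Hence $H^1(\mathcal O_Y(1))=0$.

In particular $P$ is the form attached to $Y$. By (1) and the case $m=2$ of (2),
$$(1-t)\nu(R)+t\nu(H_2)\le(\tfrac83+2t)|a|.\tag{8}$$
Here $\nu(H_2)=\sum_{j\ge1}\dim A_2/F_{<j}$, where $F_{<j}$ is spanned by the monomials of weight less than $j$. Note also that, by Step 2, $Y$ contains no plane curve of degree at least 4.

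**Step 4: $Y$ is reduced.**

Suppose $E$ is the support of a multiple component, with ideal $I\subset\mathcal O_Y$ and degree $e$. By Step 1, $E$ is smooth and $I^2$ defines a CM double curve $E_2$. Put $c=h_E(1)\le e+1$ and $c_2=h_{E_2}(1)$.

Use $\rho_\Pi$, where $\Pi$ is the span of $E$. Then $\nu(R)=4e+k$ with $k\geq0$, and $k\ge1$ unless $Y=E_2$. Also, by Step 2,
$$\nu(H_2)\ge h_E(2)+h_{E_2}(2)\ge c+c_2+3e.$$
So (8) gives
$$(\tfrac43-t)e+(1-t)k+t(c_2-c)\le\tfrac83.\tag{9}$$
This excludes $e\ge4$. If $e=3$, then either $k\ge1$, or $Y=E_2$ and $c_2=N\ge5>c$. Both contradict (9). If $e=2$, then $k\ge1$ because $d\ge6$, and $c_2>c$ because $E_2$ is not a plane quartic. This also contradicts (9).

So $E$ is a line, and its multiplicity is exactly 2 by Step 1. Let $Y''$ be the residual curve. It is smooth at the points of $E\cap Y''$, and this intersection has length $k$. Since $c_2\ge3$, inequality (9) leaves two cases.

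*Case $k=1$.* The scheme $E_2\cap Y''$ has length 2, while $h^0(\mathcal O_{E_2}(1))\ge3$. So some nonzero section of $\mathcal O_Y(1)$ vanishes on $Y''$, and $h_{Y''}(1)\le N-1$. Apply (5) to $Y''$. We have $h=d-2$ and $n_\Pi=n$. Either $\nu(R)=2d$, or $\nu(R)=2d-2$ and $b=1$. In both cases the left side of (5) is at least $\frac83N-2-t$. This exceeds $\frac83(N-1)$, a contradiction.

*Case $k=2$ and $c_2=3$.* Let $W$ be the space of equations of the plane spanned by $E_2$, and let $W+\mathbb Cy$ be that of $E$. Give $W$ weight 0, give $y$ weight 1, and give the two remaining coordinates weight 2. Thus $|a|=5$. We have $W\subset I^2$, and $y$ generates $I$ near $E$.

The double line contributes 8 to $\nu(R)$. Consider a branch outside the plane that meets $E$ with multiplicity $i$. It contributes at least $4i$, because the ideal of §2.2 lies in $(z,y)^2$. At most one component of $Y''$ lies in the plane. If there is one, it is a line and contributes at least 3. Hence $\nu(R)\ge15$, and some branch meeting $E$ lies outside the plane.

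The subspaces $F_{<4}$ and $F_{<3}$ of $A_2$ vanish on $E$ and $E_2$, so they have codimension at least 3 and 5. We claim that $F_{<2}=W^2+yW$ has codimension at least 7.

- Suppose $y^2\notin WV$ in $A_2$. Then $WV$ has codimension 6. Orders of vanishing on a branch outside the plane, at a point of $E$, show that $F_{<2}\ne WV$.
- Suppose $y^2\in WV$. Then $W$ generates $I^2$, so $WV/F_{<2}$ surjects onto $I^2/I^3\cong\mathcal O_{E\cap Y''}$. This has length 2, and $WV$ has codimension 5.

Thus $\nu(H_2)\ge3+5+7+7=22$. Now (8) gives $15+7t\le\frac{40}3+10t$, that is, $t\ge5/9$. This is a contradiction.

**Step 5: $\mathcal O_{\mathcal Y}(1)\cong\hat\omega^2$ near $Y$.**

Suppose $Y$ has an unmarked genus-zero tail, of degree $e$. Its complement has $c\le N-e$ and $h=d-e$. Then (5) gives $\frac83N-2e\le\frac83(N-e)$, which is false. So $Y$ lies in $\mathcal G$.

The surface $\mathcal Y$ is normal near $Y$. Write $L=\mathcal O_{\mathcal Y}(1)=\hat\omega^2(D)$, where $D$ is a Cartier divisor supported on $Y$. Away from $0$ this identifies $\Phi(L)$ with $\Lambda_t$. Completing the family and comparing degrees in (7) shows that, under this identification, $\Phi(L)=\Lambda_t-\frac13D^2\,[0]$.

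Choose $f\in\mathcal I_t$ of degree $k>0$ with $f(x)\ne0$. Then
$$0=\operatorname{ord}_0f(L)=\operatorname{ord}_0f-\tfrac k3D^2,$$
where on the right $f$ is viewed as a section of $k\Lambda_t$. By (6), $\operatorname{ord}_0f\ge0$. By Zariski's lemma, $D^2\le0$, with equality only if $D$ is a rational multiple of the fibre. So equality holds. Since $Y$ is reduced, the multiple is an integer. Thus $B$ maps to $Q$ near $0$. ∎

## 4. Singularities, walls and smooth curves

By Proposition 3, $\mathcal U_t$ is an open substack of $\mathcal A$, and $\mathcal L_t$ descends to $\Lambda_t$ on it. Put $\tau=3t/4<3/8$, so that $\Lambda_t$ is a positive multiple of $\kappa-(2+\tau)\lambda$.

We use the characters of curves with $\mathbb G_m$-action [AFS2]. Up to a common sign, they are sums of local terms.

- A branch at a fixed point, with local parameter of weight $w$, contributes $(c-1)^2w$ to $\kappa$. Here $c$ is the pole order that $\hat\omega$ allows on the branch.
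- Singularities $A_2,A_3,A_4,A_5,A_6,D_4$ with branches of weight $w$ contribute $w,\,w,\,4w,\,3w,\,9w,\,w$ to $\lambda$. Nodes and smooth points contribute nothing to $\lambda$.

We also use four test families. For $j=2,3,4,5$, the curves $y^2=x^{j+1}+c_2x^{j-1}+\dots+c_{j+1}$ form a family over a weighted projective stack. Mark the points at infinity, but only one of them when $j=5$. By the formulas above, in terms of the ample generator,
$$(\lambda,\kappa)=(1,1),\ (1,2),\ (4,9),\ (3,7).\tag{10}$$
These are the families of elliptic tails, elliptic bridges, Weierstrass genus-two tails and general genus-two tails. Attaching a fixed curve does not change $\lambda$ or $\kappa$.

**Proof of Theorem A(3).** Suppose $C\in\mathcal U_t$ has a singularity $p$ that the statement excludes. Since $\mathcal U_t$ is open, we may deform $C$ so that $p$ is its only singularity and has type $D_4$, $A_6$, $A_5$ or $A_4$. A non-dangling $A_5$ remains non-dangling, by ampleness of $\hat\omega$.

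Take the weighted blow-up of $C\times\mathbb P^1$ at $(p,0)$, using the primitive quasi-homogeneous weights of $p$ and weight 1 on the base (cf. [TV]). The special fibre is the normalization of $C$, attached nodally to the projective quasi-homogeneous model of $p$. If this creates an unmarked rational tail, contract it. We obtain a family in $\mathcal G$ with general fibre $C$ and the following degrees.

| $p$ | $D_4$ | $A_6$ | non-dangling $A_5$ | dangling $A_5$ | $A_4$ |
|---|---|---|---|---|---|
| $-(\lambda,\kappa)$ | $(1,3)$ | $(9,25)$ or $(9,24)$ | $(3,8)$ | $(3,7)$ | $(4,9)$ |

Some element of $\mathcal R_t$ of positive degree is nonzero at $C$, so $\deg\Lambda_t\ge0$ by (6). This excludes the first three columns. The last two require $\tau\ge1/3$ and $\tau\ge1/4$ respectively. ∎

We use standard facts of VGIT [Th]. The walls are rational and locally finite. If $x$ is semistable at $t_0$ but unstable on one side of $t_0$, then some $\mu_t(x,\rho)$ vanishes at $t_0$ without vanishing identically. The limit of $x$ under such a $\rho$ is semistable at $t_0$.

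**Lemma 4.** The only possible walls in $(0,1/2)$ are $1/3$, $8/21$ and $4/9$. At $8/21$, the limit curve just described is an unpointed chain of rational curves joined by an odd number of tacnodes, with an $A_4$ at each end.

*Proof.* Normalize the nodes of the limit curve and mark their preimages. The group $\mathbb G_m$ can act on each connected piece separately. By semistability, $\Lambda_{t_0}$ has zero character on every piece. On some piece, $\lambda$ has nonzero character.

Tangent branches have equal weights, and the two fixed points of a moving rational component have opposite weights. So this piece is a chain or cycle joined by tacnodes, with alternating signs. A cycle has zero characters.

In the coordinates $(\lambda,\kappa-2\lambda)$, a tacnode contributes $(1,0)$. The possible ends of a chain contribute
$$\text{marking }(0,0),\qquad A_2\ (1,-1),\qquad A_4\ (4,1),\qquad\text{dangling }A_5\ (3,1).$$
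For a chain with ends $E,E'$, the character is proportional to $E-E'$ if the number of tacnodes is even, and to $E+E'-(1,0)$ if it is odd. The slope of this vector must equal $\tau$.

The differences with slope in $(0,3/8)$ are $\pm(4,1)$ and $\pm(3,1)$. The sums with slope in this interval are $(3,1)$, $(6,2)$ and $(7,2)$. Thus $\tau\in\{1/4,\,2/7,\,1/3\}$. The vector $(7,2)$ occurs only for two $A_4$ ends, and such a piece is the whole curve. ∎

**Lemma 5.** If $(g,n)\ne(2,1)$, every smooth curve is stable for all $0<t<1/2$. For $(2,1)$, the general curve is stable for $0<t<4/9$.

*Proof.* We first prove that $\mu_0>0$ for every non-scalar $\rho$. For $n=0$ this is Chow stability of smooth curves [Mu].

For $n>0$, attach a smooth genus-three curve at each $p_i$. The result is a stable curve without elliptic tails or bridges, so its bicanonical model is Chow stable [HH]. Each attached curve has degree 10 and adds seven coordinates. Extend $\rho$ by giving these coordinates weight $\nu(p_i)$. Chow stability gives
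$$\nu(R)+20\sum\nu(p_i)<\tfrac83\Big(|a|+7\sum\nu(p_i)\Big),$$
which says $\mu_0>0$. It follows that smooth curves are stable for small $t>0$.

Consider the first $t$ at which a given smooth curve is not stable. It is semistable there, and it degenerates equivariantly to a curve $C_0\in\mathcal U_t$ with nontrivial $\mathbb G_m$-action. Every singularity of $C_0$ is smoothed in this family. So, after fixing a sign, every non-nodal singularity has branch weight $w>0$, and every node has branch weights with $w+w'>0$.

Take a piece, as in Lemma 4, on which $|w|$ is maximal. Its fixed points of negative weight must be smooth points of $C_0$. By ampleness, its fixed points of positive weight are non-nodal singularities. Hence the piece is all of $C_0$, and it has a single singular point.

By Theorem A(3) and $2g-2+n\ge3$, we get $(g,n)=(2,1)$. The singularity is either a dangling $A_5$, with $t=4/9$, or an $A_4$, with $t=1/3$. In the second case, the marked point of any equivariant smoothing is a Weierstrass point [FG, §2.3]. ∎

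## 5. Proofs of the main results

**Theorem A(1).** If $(g,n)=(2,1)$ and $t>4/9$, then $\Lambda_t$ is negative on the last family of (10), which contains the general curve. So $\mathcal R_t$ vanishes in positive degree, and all the spaces in the statement are empty.

In all other cases $X^{ss}\ne\emptyset$ by Lemma 5, and
$$\mathcal I_t\subset\mathcal R_t\subset\bigoplus_kH^0(X^{ss},k\mathcal L_t)^G.$$
The last ring is integral over $\mathcal I_t$, since $X/\!\!/G\to X_0/\!\!/G$ is finite. Its homogeneous elements are therefore rational sections on the smooth stack $\overline{\mathcal M}_{g,n}$ that are integral over $\mathcal R_t$. Such sections are regular. So the second inclusion is an equality, and $X/\!\!/G\cong\overline M_{g,n}(\alpha(t))$.

By integrality, $\mathcal I_t$ and $\mathcal R_t$ have the same base locus in $\mathcal A$. This locus is disjoint from $\mathcal U_t$. Conversely, let $C\in\mathcal A$ satisfy $f(C)\ne0$ for some $f\in\mathcal I_t$ of positive degree. Take a smoothing $\mathcal C\to B$ and trivialize $\pi_*\hat\omega^2$. The tensors of §2.4 define a map $B\to X^{ss}\subset Q$, and hence a family $\mathcal Y\to B$ with normal total space. The map $\mathcal C\to\mathcal Y$ given by $\hat\omega^2$ is finite and birational, so it is an isomorphism. Thus $C\in\mathcal U_t$. ∎

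**Theorem A(2).** Let $\mathcal W=\overline{\mathcal M}_{g,n}(\alpha(t))$, an open substack of $\mathcal A$. Let $f\in\mathcal R_t$ have positive degree. By [AFSW], the nonvanishing locus $\mathcal W_f$ has an affine good moduli space. Since $\mathcal A$ has affine diagonal, the open immersion $\mathcal W_f\to\mathcal A_f$ is affine. Its complement is therefore empty or of pure codimension one.

By the definition of $\alpha$-stability, the only divisors of $\mathcal A$ that miss $\mathcal W$ are:

- the divisor of elliptic tails;
- the divisors of elliptic bridges joining a node to a marked point;
- the Weierstrass divisor, when $(g,n)=(2,1)$ and $t>1/3$.

By (10), each is swept out by complete curves on which $\Lambda_t$ is negative, so $f$ vanishes on it. Hence $\mathcal W_f=\mathcal A_f$.

By (1), $\mathcal U_t=\bigcup_f\mathcal W_f$. So $\mathcal U_t$ is the preimage of a nonempty open subset of the irreducible good moduli space of $\mathcal W$. That open subset is $X/\!\!/G$, which is projective, so it is the whole space. ∎

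**Theorem A(4).** Lemma 4 lists the possible walls. It also shows that $8/21$ can be a wall only if $n=0$ and $g\ge5$ is odd.

In that case, take the chain of Lemma 4 with $g-4$ tacnodes. Smooth equivariantly the singularities that have the same sign as its two ends. This gives a chain of smooth curves of genera $2,1,\dots,1,2$ joined by tacnodes, which is $(2/3-\varepsilon)$-stable. The weight of $\Lambda_t$ on this degeneration is a nonzero multiple of $2-7\tau$. So the curve becomes unstable for $t>8/21$.

Now let $g\ge2$ and $(g,n)\ne(3,0),(3,1)$. Take a general curve with an unmarked genus-two tail, or a general smooth curve if $(g,n)=(2,1)$. It is $(2/3-\varepsilon)$-stable. It stays semistable across $8/21$, because separating nodes persist under specialization and the chain of Lemma 4 has neither nodes nor markings. By (10), it is unstable for $t>4/9$. So $4/9$ is a wall. ∎

**Theorem B.** We first note that $Q\to\overline H_m$ is an open immersion. Fix $k\gg0$, and consider the open subset of $\overline H_m$ where $I_m\cdot S^{k-m}V$ has its generic dimension. It contains the image of $Q$, by 3-regularity. It maps to the closure of $Q$ in the pointed Hilbert scheme, in which $Q$ is open. This provides the inverse map.

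Put $U=X^{ss}(\mathcal L_{2/m})$, a nonempty open subset of $Q$. By (3), $U\subset\overline H_m^{ss}$. The induced map $U/\!\!/G\to\overline H_m/\!\!/G$ is dominant with projective source, so it is surjective.

Let $y\in\overline H_m^{ss}$ have closed orbit. Then $y\in\overline{Gx}$ for some $x\in U$. By the Hilbert–Mumford theorem, some $\rho$ takes $x$ to a limit in $Gy$, and so $\mu^{(m)}(x,\rho)=0$. By (1) and (3), $\mu_{2/m}(x,\rho)=0$. Hence the limit of $x$ in $X$ lies in $U$. The two limits agree, so $y\in U$.

The invariant open set $U$ thus contains every closed orbit of $\overline H_m^{ss}$, and therefore equals $\overline H_m^{ss}$. The remaining assertions follow from Theorem A, Lemma 5 and (3). ∎

**Corollary C.** By §2.4, every $f\in\mathcal I_t$ gives a section of a multiple of $\Lambda_t$ on any family of reduced Gorenstein curves with $\hat\omega$ ample. If $C$ is $\alpha(t)$-stable, then by Theorem A(2) some $f$ of positive degree is nonzero at $C$. So $\Lambda_t$ has nonnegative degree on every compactified test configuration of $C$ by such curves. This is $\Theta$-semistability. The reverse inclusion is the theorem of [TV] quoted in §1. ∎

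## References

- [ADLW] K. Ascher, K. DeVleming, Y. Liu, X. Wang, *Hassett–Keel program in genus four*, arXiv:2504.20312.
- [AFS1] J. Alper, M. Fedorchuk, D. Smyth, *Finite Hilbert stability of (bi)canonical curves*, Invent. Math. 191 (2013).
- [AFS2] J. Alper, M. Fedorchuk, D. Smyth, *Singularities with $\mathbb G_m$-action and the log minimal model program for $\overline M_g$*, J. Reine Angew. Math. 721 (2016).
- [AFSW] J. Alper, M. Fedorchuk, D. Smyth, *Second flip in the Hassett–Keel program*, in three parts: *a local description* (with F. van der Wyck) and *existence of good moduli spaces*, Compos. Math. 153 (2017); *projectivity*, IMRN (2017).
- [AH] J. Alper, D. Hyeon, *GIT constructions of log canonical models of $\overline M_g$*, arXiv:1109.2173.
- [AHL] J. Alper, D. Halpern-Leistner, *The intrinsic approach to moduli theory*, arXiv:2603.21412.
- [CH] M. Cornalba, J. Harris, *Divisor classes associated to families of stable varieties, with applications to the moduli space of curves*, Ann. Sci. ÉNS 21 (1988).
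- [FG] M. Fedorchuk, M. Grimes, *VGIT presentation of the second flip of $\overline M_{2,1}$*, Michigan Math. J. 69 (2020).
- [Gi] D. Gieseker, *Lectures on moduli of curves*, Tata Institute, 1982.
- [GMP] D. Gori, L. Modin, M. Pernice, *The moduli space of admissible $A_r$-stable curves*, arXiv:2612.14163.
- [HH] B. Hassett, D. Hyeon, *Log minimal model program for the moduli space of stable curves: the first flip*, Ann. of Math. 177 (2013).
- [MS] I. Morrison, D. Swinarski, *Gröbner techniques for low degree Hilbert stability*, arXiv:0910.2047.
- [Mu] D. Mumford, *Stability of projective varieties*, Enseign. Math. 23 (1977).
- [Th] M. Thaddeus, *Geometric invariant theory and flips*, J. Amer. Math. Soc. 9 (1996).
- [TV] L. Tasin, F. Viviani, *The Hassett–Keel program via $\Theta$-stability*, arXiv:2608.14099.
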